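# Tensor tomography without convex foliations, and finite degree on Anosov surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the geodesic X-ray transform, with an arbitrary connection and Higgs field, is solenoidally injective on tensors of every order on each simple manifold of dimension at least three whose absence of conjugate points follows from scalar Sturm comparison. This includes all simple manifolds with sectional curvature at most $k$ and $k\,\mathrm{diam}^2<\pi^2$. It also includes Lam's simple manifold with no convex foliation. We further prove that, on every closed Anosov surface, smooth solutions of twisted transport equations with finite-degree right side have finite degree. This answers a question of Paternain. Both results start from a twisted Pestov identity, which shows that solutions are real-analytic in the velocity although the metric is only smooth.

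## 1. Introduction

Let $(M,g)$ be a compact connected smooth Riemannian manifold of dimension $n\ge2$, with unit sphere bundle $SM$ and geodesic vector field $X$. An *attenuation* is a function
$$\mathcal A(x,v)=A_x(v)+\Phi(x),$$
where the connection $A$ is a smooth 1-form and the Higgs field $\Phi$ is a smooth function, both with values in complex $d\times d$ matrices. We do not assume that they are skew-Hermitian. Transport equations on a nontrivial vector bundle reduce to this case by adding a complementary bundle.

Expand $u\in C^\infty(SM,\mathbb C^d)$ in fibrewise spherical harmonics, $u=\sum_{l\ge0}u_l$. We write $\deg u\le m$ if $u_l=0$ for $l>m$, so $\deg u\le-1$ means $u=0$. The function $(X+\mathcal A)u_l$ has components only in degrees $l-1,l,l+1$.

### Two problems and the known results

**Problem 1 (tensor tomography).** Let $M$ be simple. If $u|_{\partial SM}=0$ and $\deg (X+\mathcal A)u\le m$, is $\deg u\le m-1$?

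For surfaces see [PSU12, PSU13, PS20]. For $n\ge3$ the case $\mathcal A=0$, $m\le1$ is classical (Mukhometov, Anikonov–Romanov; see [Sh]). The case $\mathcal A=0$, $m=2$ is the linearized boundary rigidity problem, and it is open. The best results I know for $n\ge3$ use one of four hypotheses.

* *A sign on the curvature.* Pestov and Sharafutdinov [PeSh] treat nonpositive curvature with $\mathcal A=0$. In negative curvature, [GPSU] treats skew-Hermitian $\mathcal A$, and Paternain and Salo [PS18] treat general $\mathcal A$.
* *Little positive curvature, depending on $m$.* Let $\kappa(x,v)$ be the largest sectional curvature of a plane containing $v$. Let $k^+$ be the supremum, over geodesics $\gamma:[0,T]\to M$, of $\int_0^Tt\max(\kappa(\gamma,\dot\gamma),0)\,dt$. For $\mathcal A=0$, Sharafutdinov [Sh] requires $k^+<1/(m+1)$. There are improvements by Pestov, by Dairbekov [Da], and in [PSU15]. In all of them the permitted positive curvature tends to zero as $m\to\infty$.
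* *Real-analytic or generic data* [SU, Zh].
* *A strictly convex foliation* [UV, SUV, dHUZ, PSUZ].

In 2026 it was shown that simple manifolds need not admit convex foliations. See Lam [La] and Amar [Am], who also report independent examples by Jia and by Petrunin and Korshunov.

**Problem 2 (finite degree).** Let $M$ be a closed surface with Anosov geodesic flow. Does every smooth solution of $(X+\mathcal A)u=0$ have finite degree?

This property underlies the classification of transparent connections and pairs. It is known in negative curvature [P09, P12, GPSU, PS18]. On Anosov surfaces the inhomogeneous version is known for $\mathcal A=0$ [PSU14, Gu]. Paternain raises the Anosov case as open in the introduction of [P12].

### New results

Our hypothesis is the following *Sturm condition*:
$$\text{there is } y\in C^\infty(SM) \text{ with } y>0 \text{ and } X^2y+\kappa y<0. \tag{S}$$
It depends on neither $m$ nor $\mathcal A$.

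**Theorem A.** *Let $n\ge3$ and $\partial M\neq\emptyset$, and assume (S). Let $\mathcal A$ be any attenuation and let $m\ge0$. If $u\in C^\infty(SM,\mathbb C^d)$ vanishes on $\partial SM$ and $\deg(X+\mathcal A)u\le m$, then $\deg u\le m-1$.*

No convexity or nontrapping is assumed in Theorem A.

On a simple manifold, the attenuated ray transform is $I_{\mathcal A}f=u^f|_{\partial_+SM}$. Here $(X+\mathcal A)u^f=-f$ and $u^f|_{\partial_-SM}=0$, and $\partial_+SM$, $\partial_-SM$ are the incoming and outgoing boundaries.

**Corollary B.** *Let $(M,g)$ be simple, with $n\ge3$. Suppose that along each geodesic no nonzero solution of*
$$y''+\kappa(\gamma,\dot\gamma)\,y=0 \tag{1.1}$$
*vanishes twice. Then:*

1. *If $\deg f\le m$ and $I_{\mathcal A}f=0$, then $f=(X+\mathcal A)p$ for a smooth $p$ with $\deg p\le m-1$ and $p|_{\partial SM}=0$.*
2. *The geodesic X-ray transform is solenoidally injective on symmetric tensors of every order.*
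3. *If two pairs $(A,\Phi)$ and $(A',\Phi')$ have the same parallel transport along all maximal geodesics, then $A'=G^{-1}dG+G^{-1}AG$ and $\Phi'=G^{-1}\Phi G$ for a smooth $G:M\to GL(d,\mathbb C)$ with $G|_{\partial M}=\mathrm{Id}$.*

The hypothesis of Corollary B holds in each of the following cases.

* The sectional curvature is at most $k$ and $k\,\mathrm{diam}(M)^2<\pi^2$. This follows from Sturm comparison. No larger constant excludes conjugate points.
* $k^+<1$. Indeed, between two zeros of a solution we would have $\int y'^2=\int\kappa y^2\le k^+\int y'^2$.
* $M$ is Lam's five-dimensional simple ball, which contains a closed minimal surface and has no strictly convex foliation. The proof of [La, Proposition 5.3] excludes conjugate points by exactly such a scalar comparison.

For $n\ge3$ this hypothesis is stronger than the absence of conjugate points. **Problem 1 for arbitrary simple manifolds is therefore not settled here.** Problem 2 is settled completely.

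**Theorem C.** *Let $M$ be a closed Anosov surface and $\mathcal A$ any attenuation. If $u\in C^\infty(SM,\mathbb C^d)$ and $(X+\mathcal A)u$ has finite degree, then $u$ has finite degree.*

**Corollary D.** *The conclusion of Theorem A holds on every compact connected surface with nonempty strictly convex boundary, no conjugate points and hyperbolic trapped set.*

### Method

The starting idea is that of Paternain, Salo and Uhlmann [PSU12]. As in Kodaira's vanishing theorem, they twist the Pestov identity by a large power $e^{sw}$ of an integrating factor, so that its curvature term becomes definite. Their holomorphic integrating factors are not available in our settings. We twist instead by the $s$-th symmetric power of $T^*M$ and use the factor $y^{-s}$. Condition (S) then makes the curvature term definite.

Letting $s\to\infty$ gives analyticity in $v$ (§2). The large parameter absorbs the attenuation, as it does in [PS18]. That paper also points out the relevance of fibrewise analyticity.

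For $n\ge3$, analyticity in $v$ gives unique continuation in $x$ across every hypersurface (§3). This resembles the partial analyticity theorems of Tataru [Ta] and Robbiano–Zuily [RZ], which we do not use. For surfaces, we continue the solution holomorphically in the transport twistor space of Bohr and Paternain [BP] (§5).

## 2. Analyticity in the velocity

**Proposition 2.1.** *Assume (S), with $n\ge2$. Let $u\in C^\infty(SM,\mathbb C^d)$ vanish to infinite order on $\partial SM$, which may be empty. If $f=(X+\mathcal A)u$ has finite degree, then there are $C,\delta>0$ with*
$$\|u_l\|_{L^2(SM)}+\|Xu_l\|_{L^2(SM)}\le Ce^{-\delta l}\quad\text{for all } l. \tag{2.1}$$

### Notation

We use the semibasic tensor calculus of [Sh], written on the orthonormal frame bundle $O(M)$. A tensor field on $TM\setminus0$ is an equivariant array of functions of a frame $(e_j)$ and of $v\in\mathbb R^n\setminus0$. Tensors carry the Hilbert–Schmidt norm.

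Let $D_j=\partial/\partial v_j$, and let $\nabla_j$ be the horizontal lift of $e_j$. Both act componentwise. Then $X=\sum v_j\nabla_j$ and
$$[D_i,D_j]=[D_i,\nabla_j]=0,\qquad [D_j,X]=\nabla_j .$$
For a tensor $F$ of rank $r$, the Ricci identity gives
$$[\nabla_i,\nabla_j]F=-\sum_k\langle R(e_i,e_j)v,e_k\rangle D_kF+O(r|F|).$$
Pointwise estimates are made at $|v|=1$, and integrals are over $O(M)\times S^{n-1}$. Constants are independent of $r$ and of the integer $s$ below.

Normalize $y\ge1$. Extend $u,y$ homogeneously in $v$ with degree $0$, and extend $\mathcal A,f$ with degree $1$. Put
$$b=-\frac{Xy}{y},\qquad Y_j=\nabla_j-bD_j,\qquad T_{jk}=-\langle R(e_j,v)v,e_k\rangle-\frac{X^2y}{y}\delta_{jk}.$$
Since $b^2-Xb=X^2y/y$, we have
$$[D_k,Y_j]=-(D_kb)D_j,\qquad [Y_j,Y_k]F=O(|DF|+r|F|), \tag{2.2}$$
$$[X,Y_j]F=bY_jF-\sum_kT_{jk}D_kF+O(r|F|). \tag{2.3}$$
The vector $v$ is an eigenvector of the symmetric matrix $T$. By (S), $T\ge c>0$ on $v^\perp$.

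Let $\mu=(|v|/y)^{2s-2}$, so that $X\mu=(2s-2)b\mu$. Set $(F,G)=\int\langle F,G\rangle\mu$, with norm $\|\cdot\|=\|\cdot\|_s$. These norms are nonincreasing in $s$. Define
$$E_0=\|u\|_0,\qquad E_s=\|D^su\|_s+\|YD^{s-1}u\|_s\quad(s\ge1).$$

Fix $s\ge3$ and write
$$p_j=D_jD^{s-2}u,\qquad q_j=Y_jD^{s-2}u,\qquad U_{jk}=D_jp_k,\qquad Z_{jk}=Y_jp_k .$$
Thus $U=D^su$ and $Z=YD^{s-1}u$. Put
$$E=E_s,\qquad N=s(\|p\|+\|q\|)\le sE_{s-1},\qquad \mathcal R=N(E+N).$$

### Step 1: integration by parts

Let $\ell=\log\mu$. Its first and second derivatives are $O(s)$. For $P\in\{D_j,Y_j\}$ put $P^\dagger=-P-(P\ell)$. Then
$$(PF,G)-(F,P^\dagger G)=\int P(\mu\langle F,G\rangle).$$
The fields $\nabla_j$ are divergence free. If $h$ is homogeneous of degree $\lambda$, then
$$\int_{S^{n-1}}D_jh=(\lambda+n-1)\int_{S^{n-1}}v_jh.$$
In every use below, $\mu\langle F,G\rangle$ has degree $0$ or $1$ and vanishes over $\partial M$. Hence
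$$(PF,G)=(F,P^\dagger G)+O(\|F\|\,\|G\|). \tag{2.4}$$

Define
$$a=\sum_jD_j^\dagger q_j,\qquad a'=\sum_jY_j^\dagger p_j,\qquad \Gamma=\sum_{j,k}(Z_{jk},Z_{kj})\in\mathbb R .$$
By (2.2), $D_kq_j=Z_{jk}+O(|p|)$. Therefore
$$\|a\|+\|a'\|\le C(E+N),\qquad \|a-a'\|\le CN. \tag{2.5}$$
We claim that
$$\|a\|^2=\Gamma+O(\mathcal R/s),\qquad \|a'\|^2=\Gamma+O(\mathcal R/s), \tag{2.6}$$
$$\sum_{j,k}(Y_jq_k,U_{jk})=(a,a')+O(\mathcal R/s). \tag{2.7}$$

Take $(P_j,F_j)=(D_j,q_j)$ or $(Y_j,p_j)$. Two applications of (2.4) give
$$\Big\|\sum_jP_j^\dagger F_j\Big\|^2=\sum_{j,k}(P_kF_j,P_jF_k)+\sum_{j,k}([P_k,P_j^\dagger]F_j,F_k)+O(\mathcal R/s).$$
The first sum is $\Gamma+O(\mathcal R/s)$. In the second, $[P_k,P_j^\dagger]=-[P_k,P_j]-(P_kP_j\ell)$, so $\|[P_k,P_j^\dagger]F_j\|\le C(E+N)$ by (2.2). Since $\|F_k\|\le N/s$, this proves (2.6).

Similarly, $\|[Y_j^\dagger,D_k]p_j\|\le C(E+N)$. So, modulo $O(\mathcal R/s)$,
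$$\sum_{j,k}(Y_jq_k,D_kp_j)\equiv\sum_{j,k}(q_k,Y_j^\dagger D_kp_j)\equiv\sum_k(q_k,D_ka')\equiv(a,a').$$
This is (2.7).

### Step 2: the twisted Pestov identity

Write $h=Xu$. Let $S=\operatorname{Sym}Z$ be the symmetrization of $Z$ in all $s$ indices. Commuting $D^k$ with $X$ gives
$$(X+kb)D^ku=D^kh-k\operatorname{Sym}(YD^{k-1}u).$$
Take $k=s$. Then take $k=s-1$, apply $Y_j$ and use (2.3). With $U_j=D_jp$ and $Z_j=Y_jp$, the results are
$$(X+sb)U=D^sh-sS,$$
$$(X+(s-2)b)Z_j=Y_jD^{s-1}h-(s-1)Y_j\operatorname{Sym}q-\sum_kT_{jk}U_k+O(s|p|).$$
Insert these in $\int X(\mu\langle Z,U\rangle)=0$. Since $U$ is symmetric, we obtain
$$s\|S\|^2+(s-1)\sum_{j,k}(Y_jq_k,U_{jk})+(TU,U)=(YD^{s-1}h,U)+(Z,D^sh)+O(\mathcal R). \tag{2.8}$$

The tensor $Z$ is symmetric in its last $s-1$ indices, so
$$s\|S\|^2=\|Z\|^2+(s-1)\Gamma. \tag{2.9}$$
Euler's identity gives $\sum v_jU_j=(1-s)p$, and hence $(TU,U)\ge c\|U\|^2-CN^2$. By (2.6),
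$$\Gamma+\operatorname{Re}(a,a')=\tfrac12\|a+a'\|^2+O(\mathcal R/s).$$
Taking the real part of (2.8) and using (2.7), we find
$$cE^2+\frac{s-1}2\|a+a'\|^2\le|(YD^{s-1}h,U)|+|(Z,D^sh)|+C\mathcal R. \tag{2.10}$$

### Step 3: absorbing the attenuation

Recall that $h=f-\mathcal Au$, and put
$$\rho_s=\|D^sh+\mathcal AU\|+\|YD^{s-1}h+\mathcal AZ\|.$$
The matrix $\mathcal A$ does not act on tensor indices. Thus $(\mathcal AZ,U)=(\mathcal AS,U)$ and $(Z,\mathcal AU)=(S,\mathcal AU)$. The right side of (2.10) is therefore at most $C\|S\|E+\rho_sE+C\mathcal R$.

By (2.9), (2.6) and (2.5),
$$\|S\|\le C\big(\|a+a'\|+s^{-1/2}E+N\big).$$
Young's inequality absorbs the term $C\|a+a'\|E$, and leaves
$$cE^2\le Cs^{-1/2}E^2+CN(E+N)+\rho_sE.$$
So there is $s_0$ such that
$$E_s\le C(sE_{s-1}+\rho_s)\qquad(s\ge s_0). \tag{2.11}$$

### Step 4: induction

Both $\mathcal A$ and $f$ are finite sums of terms $v^\alpha|v|^k$ with smooth coefficients on $O(M)$. Cauchy's estimates give a constant $B$ with
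$$|D^j\mathcal A|+|\nabla D^j\mathcal A|+|D^jf|+|\nabla D^jf|\le B^{j+1}j!\,.$$
Expand $\rho_s$ by the Leibniz rule. The terms of $\mathcal Au$ in which no derivative falls on $\mathcal A$ cancel. With $\beta_s=E_s/s!$ and a larger $B$, (2.11) becomes
$$\beta_s\le B^s+\sum_{j=1}^sB^j\beta_{s-j}\qquad(s\ge s_0).$$
The finitely many $\beta_s$ with $s<s_0$ are finite because $u$ is smooth. By induction, $\beta_s\le C(3B)^s$. Consequently, for $F=u$ and for $F=\nabla_ju$, the unweighted norms satisfy $\|D^sF\|_{L^2}\le C^{s+1}s!$.

These $F$ are homogeneous of degree zero. On $|v|=1$, the operator $(\sum D_j^2)^k$ multiplies $F_l$ by
$$(-1)^k\prod_{j=0}^{k-1}(l+2j)(l-2j+n-2).$$
If $4k\le l$, this has modulus at least $(l^2/2)^k$. Hence $\|F_l\|_{L^2}\le C(C_1k/l)^{2k}$ for some $C_1\ge4$. Choosing $k=\lfloor l/(eC_1)\rfloor$ gives exponential decay. Finally, $(\nabla_ju)_l=\nabla_ju_l$ and $|Xu_l|\le|\nabla u_l|$. This proves (2.1). ∎

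## 3. Unique continuation

In this section $n\ge3$. Fix $m\ge0$, and let $\Pi$ be the projection onto spherical harmonics of degree greater than $m$.

**Proposition 3.1.** *Let $M'$ be a connected smooth Riemannian $n$-manifold without boundary, with an attenuation $\mathcal A$. Suppose that $w=\sum_{l\ge m}w_l$ is smooth on $SM'$, satisfies (2.1), and solves $\Pi(X+\mathcal A)w=0$. If $w$ vanishes over a nonempty open subset of $M'$, then $w=0$.*

### Norms on a fibre

Let $\mathbb S=S^{n-1}$ and $Q=\{z\in\mathbb C^n:z\cdot z=1\}$, where the dot product is bilinear. Each $z\in Q$ has the form $e\cosh t+ie'\sinh t$, with $e,e'$ real orthonormal and $t\ge0$. Here $|z|^2=\cosh2t$.

Give $Q$ the measure defined by its $SO(n,\mathbb C)$-invariant holomorphic volume form. This measure has polynomial growth. The holomorphic vector fields $W_{jk}=z_j\partial_k-z_k\partial_j$ are divergence free for it.

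Let $\mathcal P_k$ denote the restrictions to $Q$ of $\mathbb C^d$-valued polynomials of degree at most $k$. We identify them with their restrictions to $\mathbb S$. The maximum principle, applied to the trigonometric polynomial $P(e\cos\theta+e'\sin\theta)$, gives
$$|P(z)|\le \exp(kt)\sup_{\mathbb S}|P|\qquad(P\in\mathcal P_k). \tag{3.1}$$

Put $\varepsilon=\delta/4$, with $\delta$ from (2.1), and let $\Omega=\{t<\varepsilon\}\subset Q$. Fix a smooth function $\Psi\ge0$ of $|z|^2$ such that $\Psi=0$ on $\Omega$, $\Psi\ge5t$ for $t\ge2\varepsilon$, and $\Psi=|z|^2$ for large $|z|$. For integers $L\ge1$ define
$$|P|_L^2=\int_Q|P|^2e^{-L\Psi}.$$
The following facts hold with constants independent of $L$.

* **(a)** $\sup_{\mathbb S}|P|\le C\|P\|_{L^2(\Omega)}\le C|P|_L$.
* **(b)** If $P\in\mathcal P_k$ and $k\le2L$, then $\big|\,|z|P\,\big|_L\le C|P|_L$ and $|P|_L\le Ce^{2\varepsilon k}\sup_{\mathbb S}|P|$.
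* **(c)** The norm is $O(n)$-invariant, the projection $\Pi$ is orthogonal, and $|W_{jk}P|_L\le L|P|_L$ on $\mathcal P_L$.

Fact (a) is the mean value inequality. For (b), (3.1) gives
$$\int_{t\ge2\varepsilon}|z|^2|P|^2e^{-L\Psi}\le\sup_{\mathbb S}|P|^2\int_Q|z|^2e^{-\Psi/5}.$$
Combine this with (a), and with (3.1) on the compact set $\{t\le2\varepsilon\}$.

For (c), invariance makes each $W_{jk}$ skew-adjoint on polynomials. The spherical Laplacian $\sum_{j<k}W_{jk}^2$ is then self-adjoint, so its eigenspaces are orthogonal. The eigenvalues of $W_{jk}$ on $\mathcal P_L$ have modulus at most $L$.

### Division by a linear function

**Lemma 3.2.** *Let $h(z)=\zeta\cdot z$ with $\zeta\in\mathbb C^n\setminus0$. If $P$ is holomorphic on $\Omega$ and $hP\in\mathcal P_m$, then $P\in\mathcal P_{m-1}$.*

*Proof.* We may take $d=1$. Let $F$ be a polynomial of degree at most $m$ representing $hP$, and let $H=\ker h$. Since $n\ge3$, there is a real unit vector $v_0\in H$.

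The form $z\cdot z$ has rank at least $n-2\ge1$ on $H$. If the rank is at least two, $z\cdot z-1$ is irreducible on $H$. If the rank is one, it equals $(\lambda-1)(\lambda+1)$ with $\lambda$ linear. In both cases it is squarefree, and each irreducible component of $Q\cap H$ contains $v_0$ or $-v_0$.

Now $F$ vanishes on $Q\cap H$ near $\pm v_0$, and hence on all of $Q\cap H$. So $F=(z\cdot z-1)G$ on $H$, with $\deg G\le m-2$. Extend $G$ to $\mathbb C^n$ with the same degree. Then $F-(z\cdot z-1)G=hP'$ with $\deg P'\le m-1$, and $P=P'$ on $\Omega$. ∎

**Lemma 3.3.** *There is $C$ such that, for all $L\ge1$, all $\zeta\in\mathbb C^n$, and all $P\in\mathcal P_L$ with no components of degree less than $m$,*
$$|\zeta|\,|P|_L\le C\sqrt L\;|\Pi((\zeta\cdot z)P)|_L .$$

*Proof.* Assume $|\zeta|=1$ and put $h=\zeta\cdot z$. We first prove the estimate without $\Pi$.

For $W=W_{jk}$, set $W^\flat=W-L(W\Psi)$. Integration by parts gives $(W^\flat F,G)_L=-(F,\overline WG)_L$ in the inner product of $|\cdot|_L$. Since $P$ is holomorphic and $\overline WW\Psi=O(|z|^2)$, fact (b) gives
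$$|W^\flat P|_L^2=L\,(P,(\overline WW\Psi)P)_L\le CL|P|_L^2 .$$
Put $G=G_{jk}=(W_{jk}h)P$, which is holomorphic. Then
$$|G|_L^2=(P,\overline W(\bar hG))_L=-(W^\flat P,\bar hG)_L\le C\sqrt L\,|P|_L|hP|_L,$$
where the last step applies (b) to $hP$. On $Q$ we have $\zeta_kP=z_khP+\sum_jz_jG_{jk}$. Using (b) again,
$$|P|_L^2\le C|hP|_L^2+C\sum_{j,k}|G_{jk}|_L^2\le C\sqrt L\,|P|_L|hP|_L .$$

It remains to show that $|(1-\Pi)(hP)|_L\le C|\Pi(hP)|_L$. The space $\mathcal P_m$ is finite dimensional and $|\cdot|_L\le|\cdot|_1$. So it suffices to prove
$$\|(1-\Pi)(hP)\|_{L^2(\mathbb S)}\le C\|\Pi(hP)\|_{L^2(\Omega)},$$
uniformly in $\zeta$ and in the degree of $P$.

If this fails, there are sequences $\zeta_i\to\zeta$ and $P_i$ such that $h_iP_i\to F$ locally uniformly on $\Omega$, with $0\ne F\in\mathcal P_m$. Near any point of $\Omega$, choose holomorphic coordinates $(\xi_1,\xi')$ in which $h$ has no zero on a set $\{|\xi_1|=r,\ |\xi'|\le r'\}$. The $P_i$ converge uniformly on that set, and hence on the polydisc by the maximum principle.

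Thus $P_i\to P_\infty$ locally uniformly on $\Omega$, and $hP_\infty=F$. By Lemma 3.2, $P_\infty\in\mathcal P_{m-1}$. But $P_\infty$ has no components of degree less than $m$. So $P_\infty=0$ and $F=0$, a contradiction. ∎

### A Carleman estimate without convexity

By (c), the norm $|\cdot|_L$ is defined intrinsically on each fibre $S_xM'$. For a real function $\psi$ on $M'$ and $\tau>0$, put
$$\|F\|_*^2=\int_{M'}e^{2\tau\psi}|F(x,\cdot)|_L^2\,d\mathrm{vol}.$$

**Lemma 3.4.** *Let $\psi$ be smooth near $x_0$, with $d\psi(x_0)\ne0$. There are a neighbourhood $O$ of $x_0$ and constants $\Lambda,C$ such that, for $L>m$ and $\tau=\Lambda L$,*
$$\|F\|_*\le C\|\Pi(X+\mathcal A)F\|_*$$
*for every smooth $F=\sum_{l=m}^LF_l$ compactly supported over $O$.*

*Proof.* Until $\Lambda$ is fixed, constants are independent of both $\Lambda$ and $L$. Let $r=\tau^{-1/2}$. Suppose first that $F$ is supported over a ball $B(x_1,r)$ with $x_1$ near $x_0$.

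Use normal coordinates at $x_1$ and a radially parallel orthonormal frame. Then
$$X=v\cdot\partial_x+\sum\alpha_{ij}(x)v_i\partial_{x_j}+\sum\gamma_{ijk}(x)v_iW_{jk},\qquad \alpha_{ij},\gamma_{ijk}=O(|x|),$$
uniformly in $x_1$. Put $\theta=\tau\,d\psi(x_1)$, so that $|\theta|\ge c\tau$. Since $\tau r^2=1$, the weights $e^{\tau\psi}$ and $e^{\tau\psi(x_1)+\theta\cdot x}$ are uniformly comparable on the ball.

Take the Fourier transform in $x$ of $e^{\theta\cdot x}F$, and apply Lemma 3.3 with $\zeta=i\xi-\theta$. Plancherel's theorem gives
$$\|\partial_xF\|_*+\tau\|F\|_*\le C\sqrt L\,\|\Pi(v\cdot\partial_x)F\|_* .$$
By (b) and (c), the right side is at most
$$C\sqrt L\,\Big(\|\Pi(X+\mathcal A)F\|_*+r\|\partial_xF\|_*+(rL+1)\|F\|_*\Big).$$
We have $\sqrt L\,r=\Lambda^{-1/2}$ and $\sqrt L(rL+1)\le2\tau/\Lambda$ for $\Lambda\ge1$. For large $\Lambda$ both errors are absorbed, and
$$\tau^2\|F\|_*^2\le CL\|\Pi(X+\mathcal A)F\|_*^2. \tag{3.2}$$

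For general $F$, choose functions $\chi_i(x)$ supported in such balls, with $\sum\chi_i^2=1$ and $\sum|d\chi_i|^2\le C\tau$ on $O$. Apply (3.2) to each $\chi_iF$ and sum:
$$\tau^2\|F\|_*^2\le CL\|\Pi(X+\mathcal A)F\|_*^2+CL\tau\|F\|_*^2 .$$
Since $L\tau=\tau^2/\Lambda$, the last term is absorbed when $\Lambda$ is large. ∎

### Proof of Proposition 3.1

Let $\Sigma\subset M'$ be the projection of $\operatorname{supp}w$, and suppose that it is nonempty. Since $\Sigma\neq M'$, there is a small open geodesic ball $B(x_*,\varrho)$, disjoint from $\Sigma$, whose boundary contains a point $x_0\in\Sigma$. Near $x_0$ put
$$\psi(x)=\varrho^2-\operatorname{dist}(x,x_*)^2-\operatorname{dist}(x,x_0)^2 .$$
Then $\psi(x_0)=0$ and $d\psi(x_0)\ne0$. On $\Sigma$ we have $\psi\le-\operatorname{dist}(\cdot,x_0)^2$.

Take $O$ and $\Lambda$ from Lemma 3.4, and take $\chi\in C_c^\infty(O)$ equal to $1$ near $x_0$. Put $w^L=\sum_{l\le L}w_l$. For $L>m$, the equation for $w$ gives
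$$\Pi(X+\mathcal A)w^L=\big((X+\mathcal A)w_L\big)_{L+1}-\big((X+\mathcal A)w_{L+1}\big)_L. \tag{3.3}$$

A spherical harmonic $P$ of degree $l$ satisfies $\sup|P|\le C(1+l)^{n/2}\|P\|_{L^2(\mathbb S)}$. Combine this with (b), (2.1) and $2\varepsilon=\delta/2$. In the norm $(\int_O|\cdot|_L^2)^{1/2}$, it follows that $w^L$ is bounded and that (3.3) is $O(e^{-\delta L/4})$.

These functions are supported over $\Sigma$, where $\psi\le0$. Also $\psi\le-c_0<0$ on $\Sigma\cap\operatorname{supp}d\chi$. Lemma 3.4 therefore gives
$$\|\chi w^L\|_*\le C\big(e^{-\delta L/4}+e^{-c_0\Lambda L}\big)\le Ce^{-c_1L},\qquad c_1>0.$$
Let $O_1$ be a neighbourhood of $x_0$ on which $\chi=1$ and $\Lambda\psi>-c_1/2$. By (a),
$$\|w^L\|_{L^2(SO_1)}\le Ce^{-c_1L/2}.$$
Letting $L\to\infty$ shows that $w=0$ over $O_1$. This contradicts $x_0\in\Sigma$. ∎

## 4. Proofs of Theorem A and Corollary B

**Lemma 4.1.** *Let $n\ge2$. Suppose that $u$ is smooth, $u|_{\partial SM}=0$ and $\deg(X+\mathcal A)u\le m$. Then $w=\sum_{l\ge m}u_l$ satisfies $\deg(X+\mathcal A)w\le m$ and vanishes to infinite order on $\partial SM$.*

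*Proof.* The first claim holds because $\deg(u-w)\le m-1$.

Let $x_n$ be the distance to the boundary, and put $v_n=Xx_n$. Suppose that $w=x_n^k\tilde w$ near the boundary, with $\tilde w$ smooth. This is true for $k=1$. Then
$$(X+\mathcal A)w=kx_n^{k-1}v_n\tilde w+O(x_n^k).$$
So, over each boundary point, $v_n\tilde w$ is a polynomial in $v=(v',v_n)$ of degree at most $m$. Write it as $F_0(v')+v_nF_1(v)$.

The polynomial $F_0$ vanishes for $|v'|=1$. It is therefore divisible by $|v'|^2-1$, which equals $-v_n^2$ on the sphere. Hence $\deg\tilde w\le m-1$ over $\partial M$. But $\tilde w$ has only components of degree at least $m$, so it vanishes there. Induction on $k$ finishes the proof. ∎

*Proof of Theorem A.* By Lemma 4.1 and Proposition 2.1, $w$ satisfies (2.1). Attach an open collar to $M$, extend $g$ and $\mathcal A$ smoothly, and extend $w$ by zero. The extension is smooth and satisfies the hypotheses of Proposition 3.1. Hence $w=0$. ∎

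*Proof of Corollary B.* We first verify (S). Extend $M$ slightly, and let $\gamma:[0,T]\to M$ be a maximal geodesic, possibly with $T=0$. By strict convexity, its extension leaves $M$ immediately at both ends.

The absence of solutions with two zeros is stable under small changes of the interval and of the coefficient. So there are $\eta>0$ and a smooth $k(t)>\kappa(\gamma,\dot\gamma)$ such that $y''+ky=0$ has a positive solution $y_\gamma$ on $[-\eta,T+\eta]$.

Take a thin flow box around this orbit, with coordinates $(t,z)$ in which $X=\partial_t$. Choose it so that both ends lie outside $SM$ and $\kappa<k(t)$ throughout. Let $\chi(z)\ge0$ be a cutoff that is positive on the central orbit. Then $\chi(z)y_\gamma(t)$, extended by zero, is smooth on $SM$. It satisfies $(X^2+\kappa)(\chi y_\gamma)\le0$, strictly wherever it is positive. By compactness, a finite sum of these functions satisfies (S).

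(1) We use [PSU12, Proposition 5.2]: on a nontrapping manifold with strictly convex boundary, for any smooth matrix attenuation, if $f$ is smooth and $I_{\mathcal A}f=0$, then $u^f\in C^\infty(SM)$. Theorem A now applies to $p=-u^f$.

(2) Apply (1) with $\mathcal A=0$ to a symmetric $m$-tensor $f$. Replace $p$ by its part of parity $(-1)^{m-1}$ in $v$. This part is a symmetric $(m-1)$-tensor that vanishes on $\partial M$. The equation $f=Xp$ says that $f$ is its symmetrized covariant derivative.

(3) We follow [PSU12, §8]. Let $\mathcal U,\mathcal U'$ be the fundamental matrix solutions for $\mathcal A,\mathcal A'$ that equal $\mathrm{Id}$ on $\partial_+SM$. Then $G=\mathcal U\,\mathcal U'^{-1}$ equals $\mathrm{Id}$ on all of $\partial SM$. The function $H=G-\mathrm{Id}$ solves
$$XH+\mathcal AH-H\mathcal A'=\mathcal A'-\mathcal A .$$
This is an attenuated transport equation with values in $\mathbb C^{d\times d}$, and its right side has degree at most one. By the regularity result just quoted and Theorem A, $G$ is a smooth function of $x$ alone. Separating degrees in $XG+\mathcal AG=G\mathcal A'$ gives the claim. ∎

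## 5. Anosov surfaces

We now prove Theorem C. After passing to a double cover, we may assume that $M$ is oriented. We use the frame of [PSU12]:
$$[X,V]=X_\perp,\qquad[V,X_\perp]=X,\qquad[X,X_\perp]=-KV,\qquad\eta_\pm=\tfrac12(X\pm iX_\perp).$$
Here $K=\kappa$ is the Gauss curvature. Write $u=\sum_{k\in\mathbb Z}u^{(k)}$ with $Vu^{(k)}=iku^{(k)}$. The operators $\eta_\pm$ shift $k$ by $\pm1$.

### Step 1: condition (S) holds

The stable and unstable bundles are transverse to the vertical bundle [Kl]. Their slopes $r^\pm$ are continuous, everywhere distinct solutions of $Xr+r^2+K=0$.

Use the classical Ermakov substitution $y=|r^+-r^-|^{-1/2}$. Then $Xy=\frac12(r^++r^-)y$, and
$$X^2y+Ky=-\tfrac14(r^+-r^-)^2y<0 .$$
The functions $y,Xy,X^2y$ are continuous. A partition of unity and mollification in flow boxes give a smooth function that approximates $y$ uniformly together with its first two $X$-derivatives. This proves (S).

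Proposition 2.1 now gives
$$\|u^{(k)}\|_{L^2}\le Ce^{-\delta|k|}. \tag{5.1}$$

### Step 2: twistor space is strongly pseudoconvex

Let $\mathbb D$ be the open unit disc, with coordinate $\omega$. Let $\mathcal Z$ be the quotient of $SM\times\mathbb D$ by the circle action generated by
$$\mathbf V=V-i(\omega\partial_\omega-\bar\omega\partial_{\bar\omega}).$$
It is diffeomorphic to the open unit disc bundle of $M$. It is a complex surface whose $(0,1)$-vectors are spanned by the images of
$$\Xi=\omega^2\eta_++\eta_-\quad\text{and}\quad\partial_{\bar\omega};$$
see [BP, BLP]. The zero section $M_0=\{\omega=0\}$ is a compact complex curve.

Identify $\mathcal Z\setminus M_0$ with $SM\times(0,\infty)$ by setting $\omega=e^{-t}$. A frame of $(1,0)$-vectors is
$$L_1=V-i\partial_t,\qquad L_2=\cosh t\,X+i\sinh t\,X_\perp .$$
The structure equations give $[L_1,\bar L_1]=0$ and
$$[L_1,\bar L_2]^{0,1}=-i(\coth t+\tanh t)\bar L_2,\qquad [L_2,\bar L_2]^{0,1}=iK\cosh t\sinh t\,\bar L_1 .$$

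Let $\sigma=ty$, with $y$ as in (S). Its complex Hessian is $H_{jk}=L_j\bar L_k\sigma-[L_j,\bar L_k]^{0,1}\sigma$. As $t\to0$ we have $\bar L_1\sigma=iy+O(t)$ and $\bar L_2\sigma=tXy+O(t^2)$. Hence
$$H_{11}=O(t),\qquad H_{12}=-iXy+iXy+O(t)=O(t),\qquad H_{22}=t(X^2y+Ky)+O(t^2).$$
The Levi form of $-\log\sigma$ on the vector $t\alpha L_1+\beta L_2$ is therefore
$$\Big|-i\alpha+\frac{Xy}{y}\beta\Big|^2-\frac{X^2y+Ky}{y}|\beta|^2+O(t)\big(|\alpha|^2+|\beta|^2\big).$$
By (S), this is positive definite for small $t$. Also $-\log\sigma\to+\infty$ as $t\to0$. So $\mathcal Z$ has an exhaustion function that is strictly plurisubharmonic outside a compact set.

### Step 3: extension of sections

We use two classical theorems.

* (Grauert [Gr].) A complex surface with such an exhaustion has a proper holomorphic map $\pi$ onto a normal Stein surface $\mathcal Z'$. This map contracts the finitely many compact irreducible curves and is biholomorphic elsewhere. The intersection matrix of these curves is negative definite.
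* ([BS, Chapter I, §§3–4].) If a coherent sheaf $\mathcal F$ on a Stein space has depth at least two everywhere, then $H^1_c(\mathcal F)=0$. Hence a section defined outside a compact set agrees with a global section outside a larger compact set. Reflexive sheaves on normal surfaces satisfy this depth condition.

Negative definiteness makes the classes of the compact irreducible curves linearly independent in $H_2(\mathcal Z;\mathbb R)\cong\mathbb R$. So $M_0$ is the only such curve.

Let $\mathcal E$ be a holomorphic vector bundle on $\mathcal Z$, and let $\varsigma$ be a holomorphic section defined outside a compact set. The sheaf $\pi_*\mathcal E$ is coherent by the direct image theorem. Apply the second theorem to $\mathcal F=(\pi_*\mathcal E)^{**}$. After enlarging the compact set, we can extend $\varsigma$ to a global section of $\mathcal F$. In particular it extends holomorphically to $\mathcal Z\setminus M_0$.

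The cokernel of $\pi_*\mathcal E\to\mathcal F$ is coherent and supported at the point $\pi(M_0)$. It is therefore annihilated by a power of the maximal ideal. So some nonzero holomorphic function near $M_0$ multiplies $\varsigma$ into a holomorphic section of $\mathcal E$. We conclude that $\varsigma$ has a pole of finite order along $M_0$.

### Step 4: application to the transport equation

Let $f=(X+\mathcal A)u$ have degree at most $m$. Define
$$\hat u=\sum_ku^{(k)}\omega^k,\qquad\hat f=\sum_{|k|\le m}f^{(k)}\omega^k,\qquad\hat{\mathcal A}=\sum_{|k|\le1}\mathcal A^{(k)}\omega^k .$$
These functions are $\mathbf V$-invariant. By (5.1), the first series converges in $L^2_{\rm loc}$ on $\{e^{-\delta}<|\omega|<1\}$. Comparing Fourier modes gives, in distributions,
$$(\Xi+\omega\hat{\mathcal A})\hat u=\omega\hat f,\qquad\partial_{\bar\omega}\hat u=0 .$$

Let $\mathcal E$ be the bundle of rank $d+1$ on $\mathcal Z$ whose sections are the maps $(F,h):SM\times\mathbb D\to\mathbb C^d\times\mathbb C$ with $\mathbf VF=0$ and $\mathbf Vh=imh$. Consider the two operators
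$$(F,h)\mapsto\big((\Xi+\omega\hat{\mathcal A})F-\omega^{m+1}\hat f\,h,\ \Xi h\big)\qquad\text{and}\qquad\partial_{\bar\omega}.$$
They transform under the circle action as $\Xi$ and $\partial_{\bar\omega}$ do, so they define a Dolbeault operator on $\mathcal E$. They commute, because the coefficients of the first are polynomial in $\omega$. By the Koszul–Malgrange theorem, $\mathcal E$ is a holomorphic vector bundle.

The pair $(\hat u,\omega^{-m})$ is annihilated by both operators. By ellipticity it is a holomorphic section of $\mathcal E$ outside a compact set. By Step 3 it extends to $\mathcal Z\setminus M_0$, with a pole of some finite order $k_0$ along $M_0$.

Uniqueness of Laurent coefficients in $\omega$ gives $u^{(k)}=0$ for $k<-k_0$. The same argument for the complex conjugate equation bounds the positive modes. This proves Theorem C. ∎

Applied to the columns of a trivializing function, Theorem C shows that every cohomologically trivial pair on an Anosov surface has a trivializing function with finite Fourier series. This is the statement left open in [P12].

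*Proof of Corollary D.* By [CEG], a surface satisfying these hypotheses embeds isometrically in a closed Anosov surface. Extend $\mathcal A$ smoothly, and extend the function $w$ of Lemma 4.1 by zero. We may pass to an oriented cover. By Theorem C, $w$ has finite degree.

Suppose that $w\ne0$, and choose $w^{(k)}\ne0$ with $|k|$ maximal. After complex conjugation if necessary, $k\ge m$. The mode $k+1$ of the equation reads
$$(\eta_++\mathcal A^{(1)})w^{(k)}=0.$$
This is a Cauchy–Riemann system, whose solutions are antiholomorphic in a suitable local frame. Since $w^{(k)}$ vanishes over an open set, it vanishes identically. This contradiction shows that $w=0$. ∎

## References

[Am] S. Amar, *A simple manifold with no convex foliation in three dimensions and above*, arXiv:2611.39351.

[BS] C. Bănică, O. Stănăşilă, *Algebraic methods in the global theory of complex spaces*, Wiley, 1976.

[BLP] J. Bohr, T. Lefeuvre, G. P. Paternain, *Invariant distributions and the transport twistor space of closed surfaces*, arXiv:2301.07391.

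[BP] J. Bohr, G. P. Paternain, *The transport Oka–Grauert principle for simple surfaces*, J. Éc. polytech. Math. 10 (2023).

[CEG] D. Chen, A. Erchenko, A. Gogolev, *Riemannian Anosov extension and applications*, J. Éc. polytech. Math. 10 (2023).

[Da] N. S. Dairbekov, *Integral geometry problem for nontrapping manifolds*, Inverse Problems 22 (2006).

[dHUZ] M. V. de Hoop, G. Uhlmann, J. Zhai, *Inverting the local geodesic ray transform of higher rank tensors*, Inverse Problems 35 (2019).

[Gr] H. Grauert, *Über Modifikationen und exzeptionelle analytische Mengen*, Math. Ann. 146 (1962).

[Gu] C. Guillarmou, *Invariant distributions and X-ray transform for Anosov flows*, J. Differential Geom. 105 (2017).

[GPSU] C. Guillarmou, G. P. Paternain, M. Salo, G. Uhlmann, *The X-ray transform for connections in negative curvature*, Comm. Math. Phys. 343 (2016).

[Kl] W. Klingenberg, *Riemannian manifolds with geodesic flow of Anosov type*, Ann. of Math. 99 (1974).

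[La] K. Lam, *Simple manifolds need not admit strictly convex foliations*, arXiv:2611.39358.

[P09] G. P. Paternain, *Transparent connections over negatively curved surfaces*, J. Mod. Dyn. 3 (2009).

[P12] G. P. Paternain, *Transparent pairs*, J. Geom. Anal. 22 (2012).

[PS18] G. P. Paternain, M. Salo, *Carleman estimates for geodesic X-ray transforms*, arXiv:1805.02163.

[PS20] G. P. Paternain, M. Salo, *The non-Abelian X-ray transform on surfaces*, arXiv:2006.02257.

[PSU12] G. P. Paternain, M. Salo, G. Uhlmann, *The attenuated ray transform for connections and Higgs fields*, Geom. Funct. Anal. 22 (2012); arXiv:1108.1118.

[PSU13] G. P. Paternain, M. Salo, G. Uhlmann, *Tensor tomography on surfaces*, Invent. Math. 193 (2013).

[PSU14] G. P. Paternain, M. Salo, G. Uhlmann, *Spectral rigidity and invariant distributions on Anosov surfaces*, J. Differential Geom. 98 (2014).

[PSU15] G. P. Paternain, M. Salo, G. Uhlmann, *Invariant distributions, Beurling transforms and tensor tomography in higher dimensions*, Math. Ann. 363 (2015).

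[PSUZ] G. P. Paternain, M. Salo, G. Uhlmann, H. Zhou, *The geodesic X-ray transform with matrix weights*, Amer. J. Math. 141 (2019).

[PeSh] L. Pestov, V. Sharafutdinov, *Integral geometry of tensor fields on a manifold of negative curvature*, Siberian Math. J. 29 (1988).

[RZ] L. Robbiano, C. Zuily, *Uniqueness in the Cauchy problem for operators with partially holomorphic coefficients*, Invent. Math. 131 (1998).

[Sh] V. Sharafutdinov, *Integral geometry of tensor fields*, VSP, 1994.

[SU] P. Stefanov, G. Uhlmann, *Boundary rigidity and stability for generic simple metrics*, J. Amer. Math. Soc. 18 (2005).

[SUV] P. Stefanov, G. Uhlmann, A. Vasy, *Inverting the local geodesic X-ray transform on tensors*, J. Anal. Math. 136 (2018).

[Ta] D. Tataru, *Unique continuation for solutions to PDE's; between Hörmander's theorem and Holmgren's theorem*, Comm. Partial Differential Equations 20 (1995).

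[UV] G. Uhlmann, A. Vasy, *The inverse problem for the local geodesic ray transform*, Invent. Math. 205 (2016).

[Zh] H. Zhou, *Generic injectivity and stability of inverse problems for connections*, Comm. Partial Differential Equations 42 (2017).
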